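\documentclass[12pt]{article}
\usepackage{hyperref,amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\hh}{{\mathbb H}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\ee}{{\mathbb E}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\cn}{{\mathcal N}}
\newcommand{\gG}{\Gamma}
\newcommand{\Hess}{\operatorname{Hess}}
\numberwithin{equation}{section}

\begin{document}
\title{Arithmeticity, random Hessians, virtual fibering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

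\begin{abstract}
Every closed arithmetic hyperbolic manifold of sufficiently large dimension $n$ has a finite cover with a circle-valued Morse function whose critical points all have index within $n^{2/3}\log n$ of $n/2$. The kernel of the induced map to $\zz$ has a classifying space with finite $k$-skeleton, where $k\ge n/2-n^{2/3}\log n$; in particular, it is finitely presented. When $n$ is even, no such kernel has a classifying space with finite $n/2$-skeleton, so the range is asymptotically sharp. The statement about kernels also holds with $\zz^b$ in place of $\zz$, for every $b$.

\paragraph{AMS classification numbers.} Primary: 20F65, 57R70, 22E40.\\
Secondary: 20F67, 60B20, 60G15.
\end{abstract}

\section*{Introduction}
This paper is about how close a closed hyperbolic manifold of high dimension comes to fibering over the circle, once one is allowed to pass to a finite cover. A group is \emph{of type $F_k$} if it has a classifying space with finite $k$-skeleton. If a closed aspherical manifold fibers over the circle, then the kernel of the map from its fundamental group to $\zz$ is of type $F_k$ for all $k$. For a hyperbolic manifold of even dimension $n$, such a kernel is never of type $F_{n/2}$. We prove that for arithmetic manifolds nothing goes wrong until one is near the middle dimension.

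The main results, Theorems~\ref{t:main} and \ref{t:morse}, concern an arbitrary closed arithmetic hyperbolic manifold $M$ of dimension $n\ge n_0$, where $n_0$ is an absolute constant. They give an integer $k\ge n/2-n^{2/3}\log n$ for which the following hold:
\begin{enumerate}[\upshape (i)]
\item for every $b\ge 1$, some finite index subgroup of $\pi_1(M)$ maps onto $\zz^b$ with kernel of type $F_k$, and
\item some finite cover of $M$ has a circle-valued Morse function with no critical points of index $\le k$ or $\ge n-k$.
\end{enumerate}
It follows that $\pi_1(M)$ has a finitely presented subgroup which is not word hyperbolic (Corollary~\ref{c:nonhyp}). We do not remove the critical points of the remaining indices, so we do not decide whether $M$ virtually fibers when $n$ is odd. We have not estimated $n_0$.

Here is some background. Closed hyperbolic $3$-manifolds virtually fiber by Agol \cite{agol}. For general closed aspherical manifolds this fails, even in odd dimensions and with word hyperbolic fundamental group \cite{aos}. Three methods have been used for negatively curved locally symmetric spaces of higher dimension.
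\begin{itemize}
\item (\emph{Flag complexes}). The right-angled constructions of aspherical spaces in Davis \cite{davis} carry a combinatorial Morse theory, in which finiteness properties are read off from the connectivity of certain flag complexes \cite{bb,jnw}. It has produced fibered hyperbolic manifolds of finite volume in dimensions $5$ and $7$ \cite{imm,guo}, perfect circle-valued Morse functions in dimension $4$ \cite{bm}, and a kernel of type $F_3$ for a cusped $8$-manifold \cite{lmp}. It depends on right-angled hyperbolic polytopes, which exist only in low dimensions.
\item (\emph{$L^2$-homology}). The theorems of Kielak \cite{kielak} and Fisher \cite{fisher} apply to arithmetic manifolds of simplest type in all dimensions. They give kernels with the homological property $FP_k(\qq)$ for $k<n/2$ (cf.\ \cite{lmp}). This property does not imply finite presentability, which Fisher, Italiano and Kielak \cite{fik} single out as being beyond the available methods.
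\item (\emph{Holomorphic forms}). For arithmetic \emph{complex} hyperbolic manifolds with $b_1>0$, Llosa Isenrich and Py \cite{lp} obtain the optimal result by using real parts of holomorphic $1$-forms, whose nondegenerate zeros all have the middle index.
\end{itemize}
As far as we know, no closed real hyperbolic manifold of dimension greater than $3$ was previously known to map to the circle with finitely presented kernel.

Our proof is closest to the third method. The Hessian of a pluriharmonic function has as many positive as negative eigenvalues. The Hessian of a \emph{random} harmonic function has nearly this property, with overwhelming probability at any given point. A finite cover will still have some points where it fails. To get past them we move the $k$-skeleton along long paths, each step being taken in a direction where the Hessian is large. Then only the average behavior along a path matters. Theorem~\ref{t:raise} gives conditions under which this motion raises the whole $k$-skeleton. Theorem~\ref{t:random} says that a Gaussian combination of Hecke translates of a single harmonic form satisfies these conditions.

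The rule for a single step is adapted from Subag's algorithm for spherical spin glasses \cite{subag}; we need it to depend continuously on a point of a $k$-complex. A related phenomenon in high dimensions is the percolation of thick points of log-correlated Gaussian fields, found by Ding, Gwynne and Zhuang \cite{dgz}.

\section{Basic definitions}\label{s:basic}
The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. We always assume $n\ge n_0$, and we increase the absolute constant $n_0$ finitely many times. Put
\begin{equation}\label{e:tk}
t:=\lfloor \tfrac14 n^{2/3}\log n\rfloor,\qquad k:=\lfloor n/2\rfloor-3t .
\end{equation}
Thus $k\ge n/2-n^{2/3}\log n$. Let $G$ be the group of orientation-preserving isometries of $\hh^n$. The norm $|\cdot|$ of a tensor is its Euclidean norm, and $\|\cdot\|$ is the operator norm.

\subsection{Raising a skeleton}\label{ss:sigma}
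Suppose $\gG\backslash\hh^n$ is a closed manifold with a smooth triangulation. Let $K$ be the $k$-skeleton of the lifted triangulation of $\hh^n$. A \emph{primitive} for $\chi\in H^1(\gG;\rr)$ is a smooth function $f$ on $\hh^n$ with $f(\gamma x)=f(x)+\chi(\gamma)$ for all $\gamma\in\gG$.

\begin{definition}
The class $\chi$ \emph{raises the $k$-skeleton} if there are a primitive $f$ and a $\gG$-equivariant cellular map $P:K\to K$ with $f\circ P>f$. The set of such classes is denoted $\Sigma^k(\gG)$.
\end{definition}

This is the homotopical invariant of Bieri, Neumann, Strebel and Renz. We need the following standard facts (see \cite{renz,br,bg}).

\begin{proposition}\label{p:renz}\hfil
\begin{enumerate}[\upshape (a)]
\item $\Sigma^k(\gG)$ is an open cone in $H^1(\gG;\rr)-\{0\}$.
\item The kernel of an epimorphism $\gG\to\zz^b$ is of type $F_k$ if and only if $\Sigma^k(\gG)$ contains every nonzero class which vanishes on the kernel.
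\item The Novikov homology of a class in $\Sigma^k(\gG)$ vanishes in degrees $\le k$.
\end{enumerate}
\end{proposition}

\subsection{Hyperbolic space}
Suppose two sides of a hyperbolic triangle have lengths $r,r'\ge1$ and enclose the angle $\theta$. By the law of cosines, the length $\ell$ of the third side satisfies
\begin{equation}\label{e:cos}
c\,\theta^2e^{r+r'}\le\cosh \ell\le\cosh(r-r')+\theta^2e^{r+r'} .
\end{equation}
For a smooth function $f$ on $\hh^n$, let $E_f(p)$ be the average of $|df|$ over the ball $B(p,1)$.

\begin{lemma}\label{l:harm}
There is an absolute positive integer $\kappa$ such that, if $f$ is harmonic and $d(x,p)\le1/n$, then $|\nabla^if(x)|\le n^\kappa E_f(p)$ for $i=1,2,3$.
\end{lemma}

\begin{proof}
Choose a nonnegative cutoff function $h$, equal to $1$ on $[0,1-2/n]$ and to $0$ on $[1-1/n,\infty)$, with $|h^{(i)}|\le Cn^i$ for $i\le2$. If $v$ is harmonic, then
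\[
v(x)=V^{-1}\int h(d(x,y))\,v(y)\,dy,
\]
where $V$ is the integral of the cutoff. The constant $V$ is at least the volume of a ball of radius $1-2/n$, hence at least $c$ times that of a unit ball. Differentiating, we see that for $i\le2$, $|\nabla^iv(x)|$ is at most $n^C$ times the average of $|v|$ over $B(p,1)$.

Apply this to $v=Xf$, where the Killing field $X$ generates the unit speed translation along a geodesic through $x$. We have $|X|\le\cosh2$ on $B(p,1)$. At $x$, $\nabla X=0$ and the entries of $\nabla^2X$ are curvature terms. So the entries of $\nabla^if(x)$, $i=1,2,3$, are bounded by $n^CE_f(p)$.
\end{proof}

\subsection{Gaussian vectors and symmetric matrices}
If $z$ is a standard Gaussian vector in a Euclidean space and $S$ is $L$-Lipschitz, then for $u>0$,
\begin{equation}\label{e:conc}
\pp\big(S(z)\le\ee S(z)-u\big)\le e^{-u^2/2L^2},
\end{equation}
and similarly for the upper tail (cf.\ \cite{ledoux}).

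Write the eigenvalues of a symmetric $n\times n$ matrix $Q$ as $\lambda_1(Q)\ge\dots\ge\lambda_n(Q)$, and put
\[
\Phi(Q):=\frac1t\sum_{i=k+3}^{k+t+2}\lambda_i(Q).
\]

\begin{lemma}\label{l:phi}\hfil
\begin{enumerate}[\upshape (a)]
\item $\Phi(Q)\le\lambda_{k+3}(Q)$ and $|\Phi(Q)-\Phi(Q')|\le t^{-1/2}|Q-Q'|$.
\item If $Q$ is a standard Gaussian vector in the space of traceless symmetric matrices, then $\ee\Phi(Q)\ge ct/\sqrt n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the Hoffman--Wielandt inequality, $\sum(\lambda_i(Q)-\lambda_i(Q'))^2\le|Q-Q'|^2$.

For (b), put $i=\lfloor n/2\rfloor-t$, so that $\Phi\ge\lambda_i$. Since $Q$ and $-Q$ have the same law, $2\,\ee\lambda_i=\ee(\lambda_i-\lambda_{n+1-i})$. The difference $\lambda_i-\lambda_{n+1-i}$ is nonnegative and is unchanged when a scalar matrix is added to $Q$. So we may compute it for a standard Gaussian vector in the space of all symmetric matrices. By rigidity of eigenvalues \cite{eyy}, with probability tending to $1$, both eigenvalues are within $n^{-2/5}$ of the corresponding quantiles of the semicircle law on $[-\sqrt{2n},\sqrt{2n}]$. These quantiles are at least $ct/\sqrt n$ apart.
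\end{proof}

\subsection{Arithmetic manifolds}\label{ss:arith}
Suppose $M$ is a closed arithmetic hyperbolic $n$-manifold. There are then a simply connected, almost $\qq$-simple algebraic group $\bG$ and a surjection $\bG(\rr)\to G$ with compact kernel, such that $\pi_1(M)$ is commensurable with the images of the congruence subgroups of $\bG(\qq)$. We identify a torsion-free congruence subgroup with its image. Arithmeticity enters through the following two theorems.
\begin{itemize}
\item (\emph{Millson} \cite{millson}, \emph{Li--Millson} \cite{lm}). For $n>7$, some torsion-free congruence subgroup $\gG_0$ has positive first Betti number.
\item (\emph{Clozel--Oh--Ullmo} \cite[Thm.~1.1]{cou}). For any such $\gG_0$, there is a double coset $\gG_0\alpha\gG_0=\coprod_{i=1}^m\gG_0\alpha_i$ in $\bG(\qq)$ whose Hecke operator,
\[
(T\Theta)(g):=\frac1m\sum_{i=1}^m\Theta(\alpha_ig),
\]
has norm at most $1/2$ on the functions of mean zero in $L^2(\gG_0\backslash G)$.
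\end{itemize}
We take $\gG_0$ small enough that $M_0:=\gG_0\backslash\hh^n$ has injectivity radius greater than $1$.

\section{Chains}\label{s:chains}
In this section $M_0=\gG_0\backslash\hh^n$ can be any closed hyperbolic manifold of injectivity radius greater than $1$. Fix a smooth triangulation of $M_0$ and let $K\subset\hh^n$ be the inverse image of its $k$-skeleton. Let $\gG$ be a subgroup of finite index in $\gG_0$, and let $f$ be a harmonic function on $\hh^n$ such that $df$ is $\gG$-invariant. ``Equivariant'' refers to $\gG$.

\subsection{More definitions}
Define the number of steps $J$, the step length $\tau$ and a distance $\rho$ by
\[
J:=n^{2\kappa+4},\qquad\cosh\tau=e^{1/J},\qquad\rho:=2\log J .
\]
Then $2\le J\tau^2\le4$, $\tau\le2n^{-\kappa-2}$ and $\rho\le C\log n$. Let $\cn\subset\hh^n$ be the inverse image of a maximal $\tau$-separated subset of $M_0$. Every point of $\hh^n$ is within $\tau$ of $\cn$. By comparing volumes, for $r\ge1$,
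\begin{equation}\label{e:count}
|\cn\cap B(x,r)|\le(Ce^r/\tau)^n .
\end{equation}
The \emph{score} of a point $p\in\cn$ is
\[
\Psi_f(p):=\Phi(\Hess f(p))-\tfrac1nE_f(p).
\]

From now on $R$ is a large integer and $a:=R^{1/3}$. The letter $A$ denotes a constant which may depend on $n$ and on the data fixed along with $M_0$, but not on $R$, $\gG$ or $f$.

\begin{definition}\label{d:chain}
A \emph{chain} based at $o\in\cn$ is a sequence $p_1,\dots,p_R$ in $\cn$ with
\[
|d(o,p_i)-a-i|\le2\qquad\text{and}\qquad d(p_i,p_{i+1})\le\rho .
\]
Its \emph{score} is $\sum\Psi_f(p_i)$. It is \emph{low} if its score is less than $2R$. Two chains $(p_i)$ and $(p_i')$ based at $o$ \emph{diverge} if $d(p_1,p_1')\ge a$.
\end{definition}

\begin{lemma}\label{l:chains}
Suppose $R$ is large.
\begin{enumerate}[\upshape (a)]
\item There are at most $\exp(CRn\log n)$ chains based at $o$.
\item In any chain, $d(p_i,p_l)\ge|i-l|-4$.
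\item If two chains diverge, then $d(p_i,p'_l)\ge a+i+l-C$ for all $i$ and $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{e:count} and (b) from the triangle inequality. For (c), measure angles at $o$. By \eqref{e:cos}, the angle between $p_i$ and $p_{i+1}$ is at most $Ae^{-a-i}$. So the angle between $p_1$ and any $p_i$ is at most $Ae^{-a}$. Again by \eqref{e:cos}, the angle between $p_1$ and $p_1'$ is at least $ce^{-a/2}$. Hence, for large $R$, the angle between $p_i$ and $p'_l$ is at least $\frac12ce^{-a/2}$. A third application of \eqref{e:cos} gives (c).
\end{proof}

\subsection{Two vector fields}
The first vector field tells us how to take one step.

\begin{lemma}\label{l:step}
Suppose $x:K\to\hh^n$ is an equivariant Lipschitz map and $\nu$ is an equivariant Lipschitz unit vector field along $x$. Then there is an equivariant Lipschitz unit vector field $e$ along $x$, orthogonal to $\nu$, such that
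\[
f(\exp\tau e(y))-f(x(y))\ge\frac{\tau^2}2\big(\Psi_f(p)-1\big)
\]
whenever $y\in K$, $p\in\cn$ and $d(p,x(y))\le\tau$.
\end{lemma}

\begin{proof}
Let $Q(y)$ be the Hessian of $f$ at $x(y)$ and put $\lambda(y)=\lambda_{k+3}(Q(y))$. For a large constant $\Lambda$, let $Q_\Lambda(y)$ be the restriction to $\nu(y)^\perp$ of the quadratic form
\[
v\mapsto Q(y)(v,v)-\big(\lambda(y)-\tfrac12\big)|v|^2-\Lambda\,df(v)^2 .
\]
The subspace $\nu(y)^\perp\cap\ker df$ has codimension at most $2$ in the tangent space. So $Q_\Lambda(y)$ has at least $k+1$ eigenvalues $\ge1/2$. Let $Q_\Lambda^+(y)$ be the endomorphism obtained from it by replacing its negative eigenvalues by $0$. This is a Lipschitz function of $y$.

Choose equivariant Lipschitz sections $s_1,\dots,s_L$ which span $\nu^\perp$ at every point. For $w\in\rr^L$ put $e_w(y)=Q_\Lambda^+(y)\sum w_is_i(y)$. We claim that some $e_w$ is nowhere zero. The $(k+1)$-st largest singular value of $w\mapsto e_w(y)$ is bounded away from $0$, uniformly in $y$. So the set of $w$ in the unit ball for which $e_w$ vanishes somewhere on a given subset of $K$ of diameter $\varepsilon$ has measure $O(\varepsilon^{k+1})$. The compact $k$-complex $\gG\backslash K$ is covered by $O(\varepsilon^{-k})$ such subsets. Letting $\varepsilon\to0$ proves the claim.

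Put $e=e_w/|e_w|$. Then $Q_\Lambda(e,e)>0$. Hence $Q(e,e)>\lambda-1/2$. Also, since $Q$ is bounded, $|df(e)|\le\tau/4$ if $\Lambda$ was chosen large enough. The segment from $x(y)$ to $\exp\tau e(y)$ lies within $2\tau\le1/n$ of $p$. By Lemmas~\ref{l:harm} and \ref{l:phi}\,(a),
\[
\lambda(y)\ge\Phi(\Hess f(p))-\tau n^\kappa E_f(p).
\]
By Taylor's formula, the increase of $f$ along the segment is at least
\[
-\frac{\tau^2}4+\frac{\tau^2}2\Big(\lambda(y)-\frac12\Big)-\frac{\tau^3}6n^\kappa E_f(p)
\ge\frac{\tau^2}2\Big(\Phi(\Hess f(p))-1-\frac43\tau n^\kappa E_f(p)\Big).
\]
Since $\frac43\tau n^\kappa\le1/n$, the lemma follows.
\end{proof}

The second vector field tells us in which direction to start.

\begin{lemma}\label{l:avoid}
Given an integer $N$, there is an $\eta>0$, independent of $\gG$, with the following property. Suppose each $o\in\cn$ is assigned, equivariantly, a set $Z(o)$ of at most $N$ points of $\hh^n-B(o,2)$. Then there is an equivariant Lipschitz unit vector field $\xi:K\to T\hh^n$ which makes an angle at least $\eta$ with the segment $[y,q]$ whenever $y\in K$, $d(y,o)\le\tau$ and $q\in Z(o)$.
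\end{lemma}

\begin{proof}
Since $k<n$, there is a $\gG_0$-equivariant Lipschitz unit vector field $\xi$ on $K$. We modify it in stages, one for each of the finitely many $\gG_0$-orbits $\cn_1,\cn_2,\dots$ in $\cn$. The balls $B(o,2\tau)$, $o\in\cn_l$, are disjoint. Trivialize the tangent bundle over each of them by radial parallel transport. Let $h_o$ be a radial cutoff function of fixed shape, supported in $B(o,2\tau)$ and equal to $1$ on $B(o,\tau)$.

Put $\eta_0=1/2$. At stage $l$ we add $h_ow_o$ to $\xi$ for each $o\in\cn_l$, where $w_o\in\rr^n$ and $|w_o|\le\eta_{l-1}/2$. To choose $w_o$, let $u_q(y)$ be the unit vector at $y$ pointing to $q$ and consider the set
\[
\{s\,u_q(y)-\xi(y)\mid0\le s\le2,\ q\in Z(o),\ y\in K,\ d(y,o)\le\tau\}.
\]
It is a union of Lipschitz images of bounded subsets of $\rr^{k+1}$. The number of these and their Lipschitz constants are bounded independently of $\gG$, $Z$ and the earlier choices. As $k+1<n$, the $\varepsilon$-neighborhood of this set has volume $O(\varepsilon)$, with the same uniformity. So there is a uniform $\eta_l\in(0,\eta_{l-1}/4]$ such that $w_o$ can be chosen at distance at least $\eta_l$ from the set. Make these choices equivariantly.

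The stages after the $l$-th move $\xi$ by at most $2\eta_l/3$. So the final field has length between $2/3$ and $4/3$, and it stays at distance at least $\eta_l/3$ from the segments $[0,2]\,u_q(y)$ considered at stage $l$. Now normalize it.
\end{proof}

\subsection{When can the $k$-skeleton be raised?}

\begin{theorem}\label{t:raise}
Given $N$, there is an $R_0$, independent of $\gG$ and $f$, such that for $R\ge R_0$ the following two conditions imply that the class of $df$ lies in $\Sigma^k(\gG)$.
\begin{enumerate}[\upshape (i)]
\item $|df|\le R^{3/5}$ everywhere.
\item No point of $\cn$ is the base of $N$ pairwise divergent low chains.
\end{enumerate}
\end{theorem}

\begin{proof}
For each $o\in\cn$ choose, equivariantly, a maximal family of pairwise divergent low chains based at $o$. Let $Z(o)$ be the set of their first points. By (ii), $|Z(o)|<N$. By maximality, the first point of any low chain based at $o$ is within $a$ of $Z(o)$. Let $\xi$ be the vector field of Lemma~\ref{l:avoid}.

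Define equivariant Lipschitz maps $x_s:K\to\hh^n$, for $0\le s\le JR$, as follows. Put $x_0(y)=\exp a\xi(y)$. Given $x_s$, let $\nu(y)$ be the unit vector at $x_s(y)$ pointing away from $y$, take $e$ from Lemma~\ref{l:step}, and put $x_{s+1}(y)=\exp\tau e(y)$.

Fix $y\in K$, write $x_s$ for $x_s(y)$, and choose $o\in\cn$ within $\tau$ of $y$. The triangle $y,x_s,x_{s+1}$ has a right angle at $x_s$. So $\cosh d(y,x_s)=e^{s/J}\cosh a$, which gives
\[
0\le d(y,x_s)-a-s/J\le e^{-2a}.
\]
Call $\{x_s\mid(i-1)J\le s<iJ\}$ the \emph{$i$-th block}. A step starting in the $i$-th block subtends an angle at most $C\tau e^{-a-i}$ at $y$. By \eqref{e:cos}, two points in the same block, or in consecutive blocks, are at distance at most $\log(C+CJ^2\tau^2)\le\rho-2$. Among the points of $\cn$ within $\tau$ of the $i$-th block, let $p_i$ be one of smallest score. These estimates show that $p_1,\dots,p_R$ is a chain based at $o$ and that $d(x_0,p_1)\le\rho$.

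This chain is not low. For if it were, we would have $d(x_0,q)\le a+\rho$ for some $q\in Z(o)$. Both $x_0$ and $q$ are at distance at least $a-2$ from $y$. By \eqref{e:cos}, the angle between $\xi(y)$ and $[y,q]$ would then be at most $Ae^{-a/2}$, which is less than $\eta$ for large $R$.

Adding up the inequalities of Lemma~\ref{l:step}, we get
\[
f(x_{JR})-f(x_0)\ge\frac{J\tau^2}2\sum_{i=1}^R\big(\Psi_f(p_i)-1\big)\ge R .
\]
By (i), $f(x_0)-f(y)\ge-aR^{3/5}=-R^{14/15}$.

Finally, let $P:K\to K$ be an equivariant simplicial approximation to $x_{JR}$, defined on a subdivision of $K$. It is cellular, and $P(y)$ lies in a common simplex with $x_{JR}(y)$. Using (i) again,
\[
f(P(y))-f(y)\ge R-R^{14/15}-AR^{3/5},
\]
which is positive for large $R$.
\end{proof}

\section{Random harmonic forms}\label{s:random}
Now let $\gG_0$ and $\alpha_1,\dots,\alpha_m$ be as in \S\ref{ss:arith}. By the Hodge theorem, there is a nonconstant harmonic function $F$ on $\hh^n$ such that $dF$ is $\gG_0$-invariant. Scale it so that the average of $|dF|^2$ over $M_0$ is $n$. Give $\gG_0\backslash G$ its invariant probability measure.

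\subsection{The invariant covariance}
A \emph{derivative at $x$} will mean a linear functional $\partial$ on smooth functions, of the form $f\mapsto df(u)$ or $f\mapsto\Hess f(u,v)$, where $u$ and $v$ are unit vectors at $x$. Given two derivatives $\partial$ and $\partial'$, define a function on $\gG_0\backslash G$ and its mean by
\[
\Theta_{\partial,\partial'}(g):=\partial(F\circ g)\,\partial'(F\circ g),\qquad
\langle\partial,\partial'\rangle:=\int\Theta_{\partial,\partial'}(g)\,dg .
\]
The pairing $\langle\ ,\ \rangle$ is $G$-invariant.

\begin{lemma}\label{l:cov}
Let $g$ be a random point of $\gG_0\backslash G$ and let $x,y\in\hh^n$.
\begin{enumerate}[\upshape (a)]
\item The second moment matrix of $d(F\circ g)$ at $x$ is the identity.
\item The second moment matrix of $\Hess(F\circ g)$ at $x$ is $\frac{2n}{n+2}$ times the identity on the space of traceless symmetric matrices.
\item If $\partial$ and $\partial'$ are derivatives at $x$ and $y$, then $|\langle\partial,\partial'\rangle|\le n^Ce^{-d(x,y)}$.
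\end{enumerate}
\end{lemma}

\begin{proof}
The two matrices commute with the isotropy group $SO(n)$, which acts irreducibly on both spaces. So they are scalar. The first has trace $n$. By Bochner's formula, the second has trace $n(n-1)$, and it acts on a space of dimension $(n-1)(n+2)/2$. This proves (a) and (b).

The integral $\int(F(gx)-F(gy))^2dg$ is a function $\psi(r)$ of $r=d(x,y)$. Since $F$ is harmonic, its Laplacian in $x$ is $2n$; that is, $\psi''+(n-1)\coth r\,\psi'=2n$. Let $s$ be a random variable on $[0,r]$ with distribution function $(\sinh s/\sinh r)^{n-1}$. Solving the equation, we find
\[
\psi'(r)=\frac{2n}{n-1}\,\ee\tanh s,\qquad
\psi''(r)=2n\,\ee\Big(1-\frac{\tanh s}{\tanh r}\Big).
\]
Since $\pp(s\le r-u)\le e^{-(n-1)u}$, we have $\ee e^{-2s}\le Ce^{-2r}$. Hence $0\le\psi'\le C$ and $0\le\psi''\le Cne^{-2r}$.

For first derivatives, $\langle\partial,\partial'\rangle=-\frac12\partial\partial'\psi(d(x,y))$. Its absolute value is at most $\frac12\max(\psi'',\psi'/\sinh r)$, and by (a) it is also at most $1$. So it is at most $Cne^{-r}$. To pass to second derivatives, fix a point $x_*$ and apply Lemma~\ref{l:harm} in each variable to
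\[
(x,y)\mapsto\int\big(F(gx)-F(gx_*)\big)\big(F(gy)-F(gx_*)\big)\,dg,
\]
which is harmonic in each variable.
\end{proof}

\subsection{Hecke translates}
For a word $w=i_1\cdots i_j$ of length $j$ in $\{1,\dots,m\}$, put $\alpha_w=\alpha_{i_1}\cdots\alpha_{i_j}$. For $z=(z_w)\in\rr^{m^j}$, define a harmonic function by
\begin{equation}\label{e:fz}
f_z:=m^{-j/2}\sum_wz_w\,F\circ\alpha_w .
\end{equation}
Its differential is invariant under $\gG_j:=\gG_0\cap\bigcap_w\alpha_w^{-1}\gG_0\alpha_w$. Write $\bG$ as a group of matrices. Let $q$ be a multiple of the level of $\gG_0$ which clears the denominators of all the $\alpha_i^{\pm1}$. Then $\gG_j$ contains the principal congruence subgroup of level $q^{2j+1}$. So
\begin{equation}\label{e:index}
[\gG_0:\gG_j]\le e^{Aj}.
\end{equation}
For $x\in\hh^n$, consider the linear maps $D_x:z\mapsto df_z(x)$ and $H_x:z\mapsto\Hess f_z(x)$.

\begin{proposition}\label{p:hecke}
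There is a constant $A_1$ such that the following hold for all large $R$, with $j=\lceil A_1R\rceil$ and with $z$ a standard Gaussian vector.
\begin{enumerate}[\upshape (a)]
\item $\|D_x\|^2\le2$ and $\|H_x\|^2\le2$ for all $x$.
\item If $d(x,y)\le3R$, then $\|D_xD_y^*\|$ and $\|H_xH_y^*\|$ are at most $n^Ce^{-d(x,y)}$.
\item $\ee\Psi_{f_z}(p)\ge ct/\sqrt n$ for all $p\in\cn$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a point $x_*$ and a left-invariant Riemannian metric on $G$. Let $\partial$ be a derivative at $x_*$, let $\partial'$ be a derivative at a point within $3R$ of $x_*$, and put $\Theta=\Theta_{\partial,\partial'}$. By \eqref{e:fz}, for all $g\in G$,
\begin{equation}\label{e:Tj}
\ee\big[\partial(f_z\circ g)\,\partial'(f_z\circ g)\big]=m^{-j}\sum_w\Theta(\alpha_wg)=(T^j\Theta)(g).
\end{equation}
Since $\gG_0\backslash G$ is compact, $|\Theta|\le A$. Right translation by an element which moves $x_*$ a distance $r$ is $Ae^r$-Lipschitz, so $\Theta$ is $Ae^{3R}$-Lipschitz. Left translations are isometries, so $T^j\Theta$ is also $Ae^{3R}$-Lipschitz.

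Suppose $T^j\Theta$ differs from its mean $\langle\partial,\partial'\rangle$ by more than $e^{-4R}$ at some point. Then it differs from its mean by more than $\frac12e^{-4R}$ on a ball of radius $e^{-7R}/A$. So the $L^2$-norm of the difference is at least $e^{-AR}$. On the other hand, this norm is at most $2^{-j}A$. For $A_1$ large this is a contradiction.

Every pair of derivatives at points within $3R$ of each other occurs on the left side of \eqref{e:Tj}. So the entries of the covariance matrices $D_xD_y^*$ and $H_xH_y^*$ are within $e^{-4R}$ of the corresponding numbers $\langle\partial,\partial'\rangle$. Now (a) and (b) follow from Lemma~\ref{l:cov}.

As $R\to\infty$, the covariance of the Gaussian matrix $H_pz$ tends, uniformly in $p$, to the one in Lemma~\ref{l:cov}\,(b). So $\ee\Phi(H_pz)\ge ct/\sqrt n$ for large $R$, by Lemma~\ref{l:phi}. By (a), $\ee E_{f_z}(p)\le\sqrt{2n}$. This gives (c).
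\end{proof}

\subsection{How many chains can be low?}
Keep $j=\lceil A_1R\rceil$. The probability of a low chain at a given base point is exponentially small in $R$. This is not enough to exclude low chains, since by \eqref{e:index} the number of base points modulo $\gG_j$ may grow at a larger exponential rate. However, divergent chains are nearly independent.

\begin{lemma}\label{l:rare}
Fix $N$. For all large $R$ and all $o\in\cn$, the probability that $f_z$ has $N$ pairwise divergent chains based at $o$, each of score less than $3R$, is at most $e^{-NR}$.
\end{lemma}

\begin{proof}
Fix $N$ pairwise divergent chains based at $o$. List their points as $p_\sigma$, where $\sigma$ runs over a set of size $NR$, and put
\[
S(z)=\sum_\sigma\Psi_{f_z}(p_\sigma).
\]
We estimate the Lipschitz constant of $S$. Choose any points $x_\sigma\in B(p_\sigma,1)$; they are within $3R$ of each other. Let $L$ stand for either $D$ or $H$. By Proposition~\ref{p:hecke} and Lemma~\ref{l:chains}, for each $\sigma$,
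\[
\sum_{\sigma'}\|L_{x_\sigma}L_{x_{\sigma'}}^*\|
\le\sum_{l\in\zz}\min\big(2,\,n^Ce^{6-|l|}\big)+CNn^Ce^{-a}\le C\log n,
\]
once $R$ is large. By the Schur test, the block matrix $(L_{x_\sigma}L_{x_{\sigma'}}^*)$ has norm at most $C\log n$. In other words, $\sum|L_{x_\sigma}v|^2\le C\log n\,|v|^2$ for all $v$. Hence
\[
\sum_\sigma|L_{x_\sigma}v|\le(CNR\log n)^{1/2}|v| .
\]
Use this with $L=H$ and $x_\sigma=p_\sigma$, and also with $L=D$ after averaging over all choices of the $x_\sigma$. By Lemma~\ref{l:phi}\,(a),
\[
|S(z+v)-S(z)|\le\big(t^{-1/2}+n^{-1}\big)(CNR\log n)^{1/2}|v| .
\]
So the square of the Lipschitz constant of $S$ is at most $CNR(\log n)/t$.

By Proposition~\ref{p:hecke}\,(c), $\ee S\ge cNRt/\sqrt n$. This is at least $6NR$, since $n\ge n_0$. By \eqref{e:conc} and \eqref{e:tk},
\[
\pp(S<3NR)\le\exp\Big(-cNR\,\frac{t^3}{n\log n}\Big)\le\exp\big(-cNRn(\log n)^2\big).
\]
By Lemma~\ref{l:chains}\,(a), there are at most $\exp(CNRn\log n)$ choices for the $N$ chains. The constants $c$ and $C$ are absolute, so the product of these two bounds is at most $e^{-NR}$ when $n\ge n_0$.
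\end{proof}

\begin{theorem}\label{t:random}
There is an integer $N$ with the following property. Fix $b\ge1$, let $z_1,\dots,z_b$ be independent standard Gaussian vectors in $\rr^{m^j}$, and for $\theta$ in the unit sphere $S^{b-1}$ put $f^\theta=\sum\theta_if_{z_i}$. Then, with probability tending to $1$ as $R\to\infty$, every $f^\theta$ satisfies conditions \textup{(i)} and \textup{(ii)} of Theorem~\ref{t:raise}.
\end{theorem}

\begin{proof}
By \eqref{e:index}, there is a constant $A_2$ such that $\gG_j$ has at most $e^{A_2R}$ orbits on $\cn$. Take $N>A_2+1$.

The function $z\mapsto E_{f_z}(p)$ is $\sqrt2$-Lipschitz and has mean at most $\sqrt{2n}$. By \eqref{e:conc}, the inequality
\begin{equation}\label{e:sup}
n^\kappa E_{f_{z_i}}(p)\le R^{3/5}/b
\end{equation}
fails with probability at most $\exp(-R^{6/5}/Ab^2)$, for large $R$. So, with probability tending to $1$, it holds for all $i$ and all $p\in\cn$. Assume it does. By Lemma~\ref{l:harm}, every $f^\theta$ then satisfies (i). Moreover,
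\[
|\Psi_{f^\theta}(p)-\Psi_{f^{\theta'}}(p)|\le2R^{3/5}|\theta-\theta'|,
\]
which is at most $1$ when $|\theta-\theta'|\le1/R$.

Choose a $1/R$-dense subset of $S^{b-1}$ with at most $(3R)^b$ points. If (ii) fails for some $f^\theta$, then for some $\theta'$ in this subset, $f^{\theta'}$ has $N$ pairwise divergent chains with a common base, each of score less than $3R$. Each $f^{\theta'}$ has the same law as $f_z$. By Lemma~\ref{l:rare}, this event has probability at most $(3R)^be^{A_2R}e^{-NR}$, which tends to $0$.
\end{proof}

\section{Closed arithmetic hyperbolic manifolds}\label{s:closed}
\subsection{Finiteness properties of kernels}
Putting together Theorems~\ref{t:raise} and \ref{t:random}, we get the main result. Recall that $k\ge n/2-n^{2/3}\log n$ is defined by \eqref{e:tk}.

\begin{theorem}\label{t:main}
There is an absolute constant $n_0$ with the following property. Suppose $M$ is a closed arithmetic hyperbolic manifold of dimension $n\ge n_0$ and $b\ge1$. Then some subgroup of finite index in $\pi_1(M)$ maps onto $\zz^b$ with kernel of type $F_k$.
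\end{theorem}

\begin{proof}
Take $N$ from Theorem~\ref{t:random}. Choose $R\ge R_0$ and $z_1,\dots,z_b$ so that every $f^\theta$ satisfies the conditions of Theorem~\ref{t:raise}. Put $\gG=\gG_j\cap\pi_1(M)$. The class of each $df^\theta$ lies in $\Sigma^k(\gG)$; in particular, it is nonzero. So $H^1(\gG;\rr)$ has a $b$-dimensional subspace whose nonzero elements all lie in $\Sigma^k(\gG)$. Since $\Sigma^k(\gG)$ is open and $S^{b-1}$ is compact, a nearby rational subspace has the same property. This rational subspace defines an epimorphism $\gG\to\zz^b$. Its kernel is of type $F_k$ by Proposition~\ref{p:renz}\,(b).
\end{proof}

\begin{remark}
If $n$ is even, then the $L^2$-Betti number of $\gG$ in degree $n/2$ is nonzero. So the kernel of an epimorphism $\gG\to\zz^b$ is never of type $F_{n/2}$ (cf.\ \cite[Thms.~1.62 and 7.2]{luck}). Thus the leading term $n/2$ in the theorem cannot be improved for even $n$.
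\end{remark}

\begin{corollary}\label{c:nonhyp}
For $M$ as in Theorem~\ref{t:main}, $\pi_1(M)$ has a subgroup of type $F_k$ which is not word hyperbolic.
\end{corollary}

\begin{proof}
Take the kernel given by the theorem with $b=1$. Its cohomological dimension is at least $n-1$. On the other hand, a word hyperbolic normal subgroup of infinite index in a torsion-free word hyperbolic group is a free product of free groups and surface groups (cf.\ \cite{rs}).
\end{proof}

\subsection{Morse functions}

\begin{theorem}\label{t:morse}
For $M$ as in Theorem~\ref{t:main}, some finite cover of $M$ has a circle-valued Morse function whose critical points all have index strictly between $k$ and $n-k$.
\end{theorem}

We use the following realization theorem, which goes back to Latour \cite{latour} and is proved in this form by Sch\"utz \cite{schutz}. Suppose $\chi$ is a class on a closed smooth manifold of dimension $n\ge6$ and that $\pm\chi\in\Sigma^2$. Suppose $D_*$ is a finite based free complex over the Novikov ring, concentrated in degrees $2,\dots,n-2$ and simple homotopy equivalent to the Novikov complex of $\chi$. Then $\chi$ is represented by a closed Morse $1$-form with exactly $\operatorname{rank}D_i$ zeros of index $i$.

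\begin{proof}[Proof of Theorem~\ref{t:morse}]
The case $b=1$ of Theorem~\ref{t:main} gives an orientable finite cover and an integral class $\chi$ on it with $\pm\chi\in\Sigma^k\subset\Sigma^2$. Let $C_*$ be the Novikov complex of $\chi$. By Proposition~\ref{p:renz}\,(c), its homology vanishes in degrees $\le k$. By the same statement for $-\chi$ and Poincar\'e duality, its cohomology vanishes in degrees $\ge n-k$.

Now we trade generators in the usual way. If $C_i$ is the lowest nonzero term and $i\le k$, then $C_{i+1}\to C_i$ is a split surjection. So a simple homotopy equivalence removes $C_i$ at the cost of adding a copy of it in degree $i+2$. Repeating this clears all degrees $\le k$. Dually, a highest term in degree $i\ge n-k$ can be traded for a term in degree $i-2$. Since $n-k-2>k$, this does not undo the first part. We obtain a complex $D_*$ concentrated in degrees strictly between $k$ and $n-k$. The realization theorem gives a Morse $1$-form in the integral class $\chi$, that is, a circle-valued Morse function.
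\end{proof}

\begin{example}(\emph{Hyperbolic corners}).
Let $X$ be the hyperbolic manifold with corners used in strict hyperbolization \cite{cd}. It is cut out of a closed arithmetic manifold along the mirrors of a finite group of commuting reflections. The right-angled reflection group trick, applied to $X$ as in \cite[\S4.1]{davis}, gives a closed manifold commensurable with that one. So in high dimensions Theorems~\ref{t:main} and \ref{t:morse} apply to it.
\end{example}

\begin{thebibliography}{99}
\bibitem{agol} I. Agol, \emph{The virtual Haken conjecture} (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. \textbf{18} (2013).
\bibitem{aos} G. Avramidi, B. Okun and K. Schreve, \emph{Homology growth, hyperbolization, and fibering}, Geom. Funct. Anal. \textbf{34} (2024).
\bibitem{bm} L. Battista and B. Martelli, \emph{Hyperbolic 4-manifolds with perfect circle-valued Morse functions}, Trans. Amer. Math. Soc. \textbf{375} (2022).
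\bibitem{bb} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997).
\bibitem{bg} R. Bieri and R. Geoghegan, \emph{Connectivity properties of group actions on non-positively curved spaces}, Mem. Amer. Math. Soc. \textbf{161} (2003).
\bibitem{br} R. Bieri and B. Renz, \emph{Valuations on free resolutions and higher geometric invariants of groups}, Comment. Math. Helv. \textbf{63} (1988).
\bibitem{cd} R. Charney and M. W. Davis, \emph{Strict hyperbolization}, Topology \textbf{34} (1995).
\bibitem{cou} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001).
\bibitem{davis} M. W. Davis, \emph{Right-angularity, flag complexes, asphericity}, Geom. Dedicata \textbf{159} (2012); arXiv:1102.4670.
\bibitem{dgz} J. Ding, E. Gwynne and Z. Zhuang, \emph{Percolation of thick points of the log-correlated Gaussian field in high dimensions}, preprint, 2024.
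\bibitem{eyy} L. Erd\H{o}s, H.-T. Yau and J. Yin, \emph{Rigidity of eigenvalues of generalized Wigner matrices}, Adv. Math. \textbf{229} (2012).
\bibitem{fisher} S. P. Fisher, \emph{Improved algebraic fibrings}, Compos. Math. \textbf{160} (2024).
\bibitem{fik} S. P. Fisher, G. Italiano and D. Kielak, \emph{Virtual fibring of Poincar\'e-duality groups}, arXiv:2506.14666.
\bibitem{guo} L. Guo, \emph{Infinitely many commensurability classes of hyperbolic 7-manifolds that fiber over the circle}, arXiv:2611.30871.
\bibitem{imm} G. Italiano, B. Martelli and M. Migliorini, \emph{Hyperbolic 5-manifolds that fiber over $S^1$}, Invent. Math. \textbf{231} (2023).
\bibitem{jnw} K. Jankiewicz, S. Norin and D. T. Wise, \emph{Virtually fibering right-angled Coxeter groups}, J. Inst. Math. Jussieu \textbf{20} (2021).
\bibitem{kielak} D. Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020).
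\bibitem{latour} F. Latour, \emph{Existence de 1-formes ferm\'ees non singuli\`eres dans une classe de cohomologie de de Rham}, Publ. Math. IH\'ES \textbf{80} (1994).
\bibitem{ledoux} M. Ledoux, \emph{The Concentration of Measure Phenomenon}, Amer. Math. Soc., 2001.
\bibitem{lm} J.-S. Li and J. J. Millson, \emph{On the first Betti number of a hyperbolic manifold with an arithmetic fundamental group}, Duke Math. J. \textbf{71} (1993).
\bibitem{lmp} C. Llosa Isenrich, B. Martelli and P. Py, \emph{Hyperbolic groups containing subgroups of type $F_3$ not $F_4$}, J. Differential Geom. \textbf{127} (2024).
\bibitem{lp} C. Llosa Isenrich and P. Py, \emph{Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices}, Invent. Math. \textbf{235} (2024).
\bibitem{luck} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.
\bibitem{millson} J. J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976).
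\bibitem{renz} B. Renz, \emph{Geometrische Invarianten und Endlichkeitseigenschaften von Gruppen}, thesis, Frankfurt, 1988.
\bibitem{rs} E. Rips and Z. Sela, \emph{Structure and rigidity in hyperbolic groups I}, Geom. Funct. Anal. \textbf{4} (1994).
\bibitem{schutz} D. Sch\"utz, \emph{Controlled connectivity of closed 1-forms}, Algebr. Geom. Topol. \textbf{2} (2002).
\bibitem{subag} E. Subag, \emph{Following the ground states of full-RSB spherical spin glasses}, Comm. Pure Appl. Math. \textbf{74} (2021).
\end{thebibliography}

\end{document}
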